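# The codimension-three conjecture with integral and modular coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kashiwara and Vilonen proved that microlocal perverse sheaves over a field of characteristic zero extend uniquely across analytic subsets of codimension three. They conjectured the same over ℤ and left positive characteristic open. We prove the statement over every commutative ring of finite global dimension, with no finiteness condition on microstalks. We also prove that subobjects extend in codimension two. The proof uses no microdifferential operators.

## 1. Introduction

Let $k$ be a commutative ring of finite global dimension, for example ℤ or any field. Let $X$ be a complex manifold of dimension $n$ and $\Omega\subset T^*X$ an open set. Let $\Lambda\subset\Omega$ be a conic Lagrangian, meaning a closed analytic subset of pure dimension $n$ on whose regular part the Liouville form vanishes. We identify holomorphic covectors with their real parts.

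Let $D^b(X;U)$ be the quotient of $D^b(k_X)$ by the complexes whose microsupport misses $U$. Let $\mu_X$ be the stack on $T^*X$ associated with $U\mapsto D^b(X;U)$.

Near a generic point $q$, the set $\Lambda$ is the conormal bundle of a complex submanifold $\Sigma$. An object microsupported in $\Lambda$ is isomorphic near $q$ to $E_\Sigma[\dim\Sigma]$ for some $E\in D^b(k)$, called its *microstalk*. The stack $\mathrm{Per}_\Lambda(k)$ of *microlocal perverse sheaves* is the full substack of $\mu_X|_\Omega$ of objects microsupported in $\Lambda$ whose microstalks lie in degree zero. This is the microlocal characterization of perversity in [KS, §10.3]. By a *subobject* we mean a morphism that is injective on microstalks, up to isomorphism.

**Theorem.** Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least $c$ in $\Lambda$. Consider the restriction functor
$$\mathrm{Per}_\Lambda(k)(\Omega)\longrightarrow \mathrm{Per}_\Lambda(k)(\Omega\setminus Y).$$

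1. If $c=1$, it is faithful.
2. If $c=2$, it is fully faithful.
3. If $c=3$, it is an equivalence.
4. If $c=2$ and $\mathcal F\in\mathrm{Per}_\Lambda(k)(\Omega)$, every subobject of $\mathcal F|_{\Omega\setminus Y}$ extends uniquely to a subobject of $\mathcal F$.

Extension does not change microstalks, so the theorem also holds for objects with finitely generated microstalks. It passes to the direct image of the stack on the projectivized cotangent bundle, which is the setting of [W] and [CKNS, §5].

For any ring $A$, we may take $A$-module objects in $\mathrm{Per}_\Lambda(\mathbb Z)$. Thus flat families over $A$, meaning those with finitely generated projective microstalks, also extend uniquely in codimension three.

### Previous results and what is new

Parts (1) and (2) are classical for finite rank over a field; see the introduction of [KV2]. Gelfand, MacPherson and Vilonen [GMV] described the stack through codimension one.

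Part (3) is the *codimension-three conjecture*, which dates from the late 1970s. Kashiwara and Vilonen [KV1, KV2] proved (3) and (4) for finite rank over a field of characteristic zero, using holonomic microdifferential modules. Petit [P] proved an analogue for holonomic DQ-modules over ℂ.

About other fields, Kashiwara and Vilonen write: "We do not know if our results are true beyond this case" [KV2, §1]. Their announcement [KV1] ends with the conjecture: "The codimension-three conjecture holds for the stack $\mathrm{Per}_\Lambda(\mathbb Z)$."

The new results are (3) and (4) over ℤ, with torsion allowed, over fields of positive characteristic, and more generally for all $k$ and all microstalks as above. This proves the integral conjecture and settles the question for all fields. I know of no earlier proof in these cases.

### Method

The setting resembles that of Haine, Porta and Teyssier [HPT]. To construct moduli of perverse sheaves over any ring, they replace sheaves by diagrams of modules of arbitrary size and detect perversity by degree conditions on local invariants. Deformations are then governed by the endomorphism complex. We work microlocally and turn extension into a deformation problem. No theorem of [HPT] is needed.

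Locally, a microlocal perverse sheaf is the associated graded of a single module with a varying real filtration (§4). Away from $Y$, these filtered models glue up to an error of positive order. We raise the order of the error along a sequence of plurisubharmonic functions (§6). The obstructions lie in $H^2$ of subquotients of the endomorphism sheaf, and they vanish by Morse theory when $c=3$ (§5). Near a point of $Y$ the gluing eventually becomes exact, and the resulting filtered module extends by continuity.

Several ideas are borrowed:

- The extra real variable is Tamarkin's.
- Lifting microsheaves to sheaves follows the work of Guillermou and Nadler–Shende.
- The filtrations are a form of the Stokes filtrations of Deligne and Malgrange.
- The induction resembles the energy induction of Fukaya–Oh–Ohta–Ono.
- The index estimate is that of Andreotti and Frankel.

## 2. Results used

We use the standard microsupport estimates for proper direct images and noncharacteristic inverse images [KS, §5.4]. We also use the following facts about a real manifold $M$ and a point $p\in T^*_xM$.

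**(K1)** [KS, §§4.3–4.4, Thm. 6.1.2]. Morphisms in $D^b(M;p)$ are given by $H^0\mu hom(F,G)_p$. The complex $\mu hom(F,G)$ is supported in $SS(F)\cap SS(G)$. For a closed embedding $i$, the complex $\mu hom(i_*F,i_*G)$ is the pullback of $\mu hom(F,G)$ under restriction of covectors. If $x$ has a basis of open neighbourhoods $O$ with $R\Gamma(O,G)=0$, then
$$R\mathcal Hom(F,G)_x\simeq R\Gamma(T^*_xM\setminus 0,\mu hom(F,G)).$$
Indeed, the remaining term of Sato's triangle is, up to shift, the colimit of $R\mathrm{Hom}(R\Gamma_c(O,F),R\Gamma(O,G))$.

**(K2)** [KS, Prop. 6.5.2, Thm. 6.5.4]. If a smooth function vanishes on $SS(F)$ in an open subset of $T^*M$, its Hamiltonian flow in that subset preserves $SS(F)$.

**(K3)** [KS, Prop. 6.1.4]. Suppose $p\neq0$ spans an isolated ray of $SS(F)\cap T^*_xM$. Then $F$ is isomorphic in $D^b(M;p)$ to some $G$ with $SS(G)\cap T^*_xM\subset\mathbb R_{\ge0}p$.

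**(K4)** [KS, Props. 6.6.1–6.6.2]. The following hold in $D^b(M;p)$, with hypotheses required only near $p$.

- If $p\in T^*_\Sigma M$ and $SS(F)$ lies over the submanifold $\Sigma$, then $F$ is a direct image from $\Sigma$.
- If $p\in T^*_\Sigma M$ and $SS(F)\subset T^*_\Sigma M$, then $F\simeq E_\Sigma$ for some $E\in D^b(k)$.
- If $p$ and $SS(F)$ consist of covectors pulled back by a submersion, then $F$ is an inverse image under that submersion.

**(K5)** [KS, Thm. 7.2.1]. Suppose that, over given conic open sets on either side, the conormal correspondence of a closed submanifold of $M'\times M$ is the graph of a homogeneous symplectomorphism. Then the constant sheaf on that submanifold, used as a kernel, gives an equivalence of the localized categories that transports microsupports.

Finally we need a minimum principle.

**(MP)** Let $U\subset\mathbb C^n$ be a ball and $\Delta\subset U$ a proper analytic subset. A positive superharmonic function on $U\setminus\Delta$ is bounded away from zero near every point of $U$.

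Indeed, $\Delta$ is polar, so the function extends to a nonnegative superharmonic function on $U$. The extension is lower semicontinuous and has no zero.

## 3. Valued local systems

A *spectral cover* of a complex manifold $N$ consists of:

- a finite holomorphic map $\varpi:L\to N$, with $L$ reduced;
- a holomorphic function $t$ on $L$ and a holomorphic map $\eta:L\to T^*N$ over $N$;
- a nowhere dense closed analytic set $\Delta\subset N$, outside which $\varpi$ is an unramified covering and the local branches $h_i$ of $t$ satisfy $dh_i=\eta_i$.

We may always enlarge $\Delta$. Write $(s;\sigma)$ for the coordinates on $T^*\mathbb R$, and put
$$\iota(q)=(\varpi(q),\operatorname{Re}t(q);-\eta(q),1)\in T^*(N\times\mathbb R).$$
Let $C_L$ be the union of the zero section and the rays through the points $\iota(q)$. It is closed, and each fibre contains finitely many rays. The *front* $\Gamma\subset N\times\mathbb R$ is the image of $(\varpi,\operatorname{Re}t)$.

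A *valuation* on a $k$-module $V$ is a map $\nu:V\to\mathbb R\cup\{\infty\}$ such that $\nu^{-1}(\infty)=0$ and each $V^{\ge s}=\{\nu\ge s\}$ is a submodule. Ours take finitely many values. Direct sums carry the minimum of the valuations of the components.

For an interval $J$, write $\mathrm{gr}^JV$ for the corresponding subquotient, and put $\mathrm{gr}^s=\mathrm{gr}^{[s,s]}$. Call $V$ *split* if every $V^{\ge s}$ is a direct summand, or equivalently if $V\simeq\bigoplus_s\mathrm{gr}^sV$ as a valued module. This property passes to each $\mathrm{gr}^JV$ and to valued direct summands.

A *valued local system* on an open subset of $N$ is a local system $V$ of $k$-modules with valuations $\nu_z$ on its stalks, such that:

**(V1)** $\nu_z(V_z\setminus0)\subset\operatorname{Re}t(\varpi^{-1}z)$.

**(V2)** In a local trivialization, $\sup_{v\ne0}|\nu_{z'}(v)-\nu_z(v)|\to0$ as $z'\to z$.

It is *of type $L$* if, in addition:

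**(V3)** Locally outside $\Delta$, we have $V=\bigoplus_iE_i$, where $E_i\setminus0$ has valuation $\operatorname{Re}h_i$.

Let $F_V$ be the subsheaf of the pullback of $V$ to $N\times\mathbb R$ with stalks
$$(F_V)_{(z,s)}=\{v:\nu_z(v)>s\}.$$
Conditions (V1) and (V2) say exactly that $F_V$ is locally constant outside $\Gamma$. To see this, consider levels just above and below the finitely many points of $\Gamma$ over $z$.

Call $V$ *weakly of type $L$* if $SS(F_V)\subset C_L$. Call it *pure at $z$* if $\nu_z$ is constant on $V_z\setminus0$.

By (V2), the filtrations near $z$ refine the filtration at $z$. Each $\mathrm{gr}^J_zV$ inherits valuations near $z$. Moreover, a splitting of $\nu_z$ decomposes $V$ near $z$ into valued local systems pure at $z$. In particular:

$(*)$ A system of type $L$ is split at every point $z$. Near $z$, it is a direct sum of systems pure at $z$.

**Lemma 1.** A system of type $L$ is weakly of type $L$.

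*Proof.* The sheaf $F_V$ is pulled back from the topology whose open sets are stable under decreasing $s$. Hence $SS(F_V)\subset\{\sigma\ge0\}$ by [KS, §3.5, Prop. 5.2.3].

Outside $\Delta$ we have locally $F_V=\bigoplus(E_i)_{\{s<\operatorname{Re}h_i\}}$. So $R=SS(F_V)\setminus C_L$ lies over $\Gamma\cap(\Delta\times\mathbb R)$. This is a subanalytic set of real codimension at least three, finite over $N$. Stratify it so that each stratum immerses in $N$.

Suppose $R\neq\emptyset$. Choose $\beta\in R$ over a point $x$ of a stratum $\Sigma$ of largest possible dimension. Near $x$, the set $R$ lies over $\Sigma$. Apply (K2) to functions on the base that vanish on $\Sigma$. For $\alpha$ conormal to $\Sigma$ at $x$, it shows that the half-line $\beta+\mathbb R_{\ge0}\alpha$ lies in $SS(F_V)$, provided it misses $C_L$.

The half-line misses $C_L$ whenever $\alpha$ avoids finitely many subspaces of dimension at most two. The conormal space has dimension at least three, and $\sigma$ is not identically zero on it. We can therefore choose such an $\alpha$ with $\sigma(\alpha)<0$. This contradicts $SS(F_V)\subset\{\sigma\geq0\}$. ∎

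Let $D=(L\times_NL)_{\rm red}$. It is a spectral cover with $t(q,q')=t(q')-t(q)$ and $\eta(q,q')=\eta(q')-\eta(q)$. If $V$ and $W$ are of type $L$, then $\mathcal Hom(V,W)$ is of type $D$ for the valuation
$$\nu_z(f)=\min_{v\neq0}\big(\nu_z(fv)-\nu_z(v)\big).$$
Conditions (V1) and (V2) are immediate, and (V3) is the decomposition into matrix blocks. We have $\nu(fg)\ge\nu(f)+\nu(g)$. By (V1), an endomorphism with $\nu>0$ is nilpotent.

For a continuous function $e\ge0$, let $\mathcal V^L_e$ be the stack associated with the prestack whose objects are the systems of type $L$ and whose morphism sheaves are
$$\mathcal Hom(V,W)^{\ge0}/\mathcal Hom(V,W)^{>e}.$$
Superscripts denote the subsheaves defined by the corresponding inequalities on $\nu$. Thus an object of $\mathcal V^L_e$ is glued from local pieces up to errors of valuation greater than $e$.

## 4. The local model

### 4.1. Making Λ a spectral cover

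Fix $p\in\Lambda$ and coordinates $(x;\xi)$ on $T^*X$. There is a symmetric matrix $A$ whose graph $\{\xi=Ax\}$ meets the tangent cone of $\Lambda$ at $p$ only in $0$. Indeed, the projectivized cone has dimension $n-1$. Containing a given point of it is either impossible or imposes $n$ independent conditions on $A$.

The map $\varpi(x;\xi)=\xi-Ax$ is then finite from a neighbourhood $L$ of $p$ in $\Lambda$ onto a ball $N\subset\mathbb C^n$ centred at $z_0$, with $\varpi^{-1}(z_0)=\{p\}$. Put
$$S(x,z)=\tfrac12x^TAx+x\cdot z,\qquad t=S(x,\varpi),\qquad \eta=x\,dz.$$
On the regular part of $L$ we have $dt=\xi\,dx+x\,dz=x\,dz$. So $L$ is a spectral cover. The map $\eta$ is injective, so distinct branches $h_i$ have distinct differentials outside $\Delta$.

From now on, $L$ denotes this cover. Define
$$\Phi(F)=Rf_!(F\boxtimes k_{\mathbb C^n})[-1],\qquad f(x,z)=(z,\operatorname{Re}S(x,z)).$$

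**Lemma 2.** For $q\in L$, the functor $\Phi$ gives an equivalence between objects of $D^b(X;q)$ microsupported in $\Lambda$ and objects of $D^b(N\times\mathbb R;\iota(q))$ microsupported in $C_L$. At a generic $q$ on a branch $h$, it sends an object with microstalk $E$ to $E_{\{s<\operatorname{Re}h\}}$, naturally in $E$.

*Proof.* Up to shift, $\Phi$ is the composite of two functors. The first is $i_*$, where $i:\mathbb C^n\times\{0\}\to\mathbb C^n\times\mathbb R_u$. The second has as kernel the constant sheaf on $\{s=u+\operatorname{Re}S(x,z)\}$. By (K5), the second is an equivalence on $\{\sigma>0\}$, with underlying transformation
$$(x,u;\sigma\xi,\sigma)\mapsto(z,u+\operatorname{Re}S(x,z);-\sigma x,\sigma),\qquad z=\xi-Ax.$$

By (K1), $i_*$ is microlocally fully faithful. We check that every object microsupported in $\{u=0\}$ near $(x,0;\xi,1)$ lies in its image. If $\xi=0$, this is (K4).

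Otherwise, choose a real coordinate $a$ on $\mathbb C^n$ whose dual coordinate is nonzero at $\xi$. Apply (K5) to the submanifold $a'=a+uu'$, with the other coordinates of $\mathbb C^n$ unchanged. This transformation sends $\{u=0\}$ to the covectors with no $du'$ component, and it sends $i_*F$ to $F\boxtimes k_{\mathbb R}$. The last part of (K4) now applies. Since $SS(i_*F)=SS(F)\times T_0^*\mathbb R$, the first assertion follows.

At a generic point, $F\simeq E_\Sigma[\dim\Sigma]$ and $S(\cdot,z)|_\Sigma$ has a nondegenerate critical point with value $h(z)$. Its real part has Morse index $\dim_{\mathbb C}\Sigma$. The Morse lemma gives, microlocally,
$$\Phi(F)\simeq E_{\{s\ge\operatorname{Re}h\}}[-1]\simeq E_{\{s<\operatorname{Re}h\}}.\qquad∎$$

We use $\Phi$ to regard objects of $\mathrm{Per}_\Lambda(k)$ as microlocal objects along $\iota(L)$. If $V$ is weakly of type $L$, then $F_V$ defines such an object, denoted $\mathrm{gr}\,V$. Indeed, where the numbers $\operatorname{Re}h_i(z)$ are distinct, its microstalks are the modules $\mathrm{gr}_z^sV$. Microstalks are locally constant on $\varpi^{-1}(N\setminus\Delta)$ by (K4).

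### 4.2. Pure objects

**Lemma 3.** Let $V,W$ be weakly of type $L$ and pure at $z$, with values $a,b$. If $a\ne b$, there are no nonzero germs of morphisms $\mathrm{gr}\,V\to\mathrm{gr}\,W$ along $\varpi^{-1}(z)$. If $a=b$, these germs are exactly the germs at $z$ of $\mathcal Hom(V,W)^{\ge0}$.

*Proof.* If $a\ne b$, the microsupports are disjoint over $z$, away from the zero section.

Let $a=b$. The point $(z,a)$ has a basis of boxes $O=U\times(a-\delta,a+\delta)$ such that $F_W$ is constant near the bottom and zero near the top. Since the filtration decreases in $s$, the cohomology of $F_W$ on a compact vertical segment is its stalk at the top endpoint. Hence $R\Gamma(O,F_W)=0$. By (K1),
$$\mathcal Hom(F_V,F_W)_{(z,a)}\simeq\bigoplus_{q\in\varpi^{-1}z}H^0\mu hom(F_V,F_W)_{\iota(q)}.$$

A sheaf morphism on such a box restricts near the bottom to a linear map $f:V\to W$. For $v\in V$, the set $\{s<\nu(v)\}$ in the box is connected, so the morphism sends $v$ to $f(v)$ throughout that set. Thus sheaf morphisms correspond exactly to maps $f$ with $\nu(f)\ge0$. ∎

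**Lemma 4.** Every germ of $\mathrm{Per}_\Lambda(k)$ at $q\in L$ is $\mathrm{gr}\,V$ for some $V$ that is weakly of type $L$ and pure at $\varpi(q)$. We can arrange that $\mathrm{gr}\,V$ vanishes at the other points of that fibre.

*Proof.* By (K3), choose a representative $G$ whose microsupport at the base point lies in the ray through $\iota(q)$. Microsupports are closed, so $SS(G)\subset C_L$ over a neighbourhood of a box $U\times[a,b]$. Shrink the box so that $\Gamma$ misses its top and bottom, and so that $\operatorname{Re}t(q)$ is the only value of $\Gamma$ in $[a,b]$ over $\varpi(q)$.

Vertical lines are noncharacteristic, and on them the microsupport lies in $\{\sigma\geq0\}$. Thus
$$R\Gamma(\{z\}\times[s,s'],G)\simeq G_{(z,s')}.$$
This gives transition maps $G_{(z,s')}\to G_{(z,s)}$ for $s\le s'$.

Let $\mathrm{pr}:U\times[a,b]\to U$ be the projection. Then $R\mathrm{pr}_*G\simeq G|_{U\times\{b\}}$ is locally constant. Replace $G$ by the cone of $\mathrm{pr}^{-1}R\mathrm{pr}_*G\to G$. This does not change the microlocal object, and now $G$ vanishes at the top.

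Take $z\notin\Delta$ with the $\operatorname{Re}h_i(z)$ distinct. The cone of the transition map across $\operatorname{Re}h_i(z)$ is the microstalk, which lies in degree zero. Descending from $b$, we see that all stalks over $z$ lie in degree zero and all transition maps are injective.

The same then holds for every $z$. Indeed, transition maps between levels outside $\Gamma$ are locally constant in $z$, and the stalk at any level equals the stalks just above it.

Put $V=G|_{U\times\{a\}}$. The transition maps define an embedding of sheaves $G\to\mathrm{pr}^{-1}V$. Explicitly, pull $G$ back by $(z,s)$ to $\{(z,s,s'):a\le s\le s'\le b\}$ and push forward by $(z,s')$. Restriction to $s=s'$ identifies the result with $G$, and restriction to $s=a$ gives the embedding.

Hence $G=F_V$ for $\nu_z(v)=\sup\{s:v\in G_{(z,s)}\}$. This system has the required properties. ∎

### 4.3. Automatic splitting

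Over ℤ, a filtration need not split. The next lemma shows that ours do.

Give a local subsystem $V'\subset V$ the induced valuation. Call it *diagonal* if, locally outside $\Delta$, there is a decomposition (V3) of $V$ with $V'=\bigoplus_i(V'\cap E_i)$.

**Lemma 5.** Let $V$ be weakly of type $L$ on a ball $U$, and pure at some $z_1\in U$. Then $V$ is of type $L$. If $V'\subset V$ is also weakly of type $L$, then $V'$ is diagonal.

*Proof.* Let $z\in U\setminus\Delta$. Near $z$, each $\mathrm{gr}^s_zV$ is weakly of type $L$: its sheaf agrees near level $s$ with $F_V$ modulo a constant subsheaf. It is also pure at $z$. By (K4) and Lemma 3,
$$\mathrm{gr}_z^sV=\bigoplus_{\operatorname{Re}h_i(z)=s}E_i\tag{1}$$
as valued local systems near $z$, where $E_i$ has valuation $\operatorname{Re}h_i$. This decomposition is functorial, since there are no morphisms between objects on different branches. It therefore suffices to show that $\nu_z$ is split.

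Let $r(z)\in(0,\infty]$ be the least length of a closed interval $J$ such that $\mathrm{gr}^J_zV$ is not split. We must show that $r=\infty$ on $U\setminus\Delta$.

*Lower semicontinuity.* If $\mathrm{gr}_z^JV$ is split at $z$, then (1) shows that it is split at all nearby points. Given $\delta>0$ and $z'$ close enough to $z$, every $\mathrm{gr}_{z'}^{J'}V$ is an interval subquotient of $\mathrm{gr}^J_zV$, where $J$ is the closed $\delta$-neighbourhood of $J'$. Hence $r(z')\ge r(z)-2\delta$. This also shows that $\{r=\infty\}$ is open.

*A harmonic upper bound.* Suppose $r(z)=b-a<\infty$, with $M=\mathrm{gr}_z^{[a,b]}V$ not split. Both $M^{>a}$ and $M/M^{\ge b}$ are split. Choose a complement $C$ to $M^{\ge b}$ in $M^{>a}$. Choose a complement to $M^{>a}/M^{\ge b}$ in $M/M^{\ge b}$, and let $M'\subset M$ be its preimage.

Then $M=C\oplus M'$ as valued local systems near $z$, and there is an exact sequence
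$$0\to\mathrm{gr}^b_zV\to M'\to\mathrm{gr}^a_zV\to0.$$
Its class is nonzero, because $C$ is split and $M$ is not. By (1), it has a nonzero component in some $\mathrm{Ext}^1(E_i,E_j)$, where $\operatorname{Re}h_i(z)=a$ and $\operatorname{Re}h_j(z)=b$.

For $z'$ near $z$, put $J'=[\operatorname{Re}h_i(z'),\operatorname{Re}h_j(z')]$. Then $\mathrm{gr}_{z'}^{J'}M'$ is an extension of a partial sum in (1) containing $E_i$ by a partial sum containing $E_j$. The latter is a step of its filtration, and the extension class has the same nonzero component. So $\mathrm{gr}^{J'}_{z'}V$ is not split, and
$$r(z')\le\operatorname{Re}(h_j-h_i)(z'),\qquad\text{with equality at }z'=z.$$

*Conclusion.* The set $\{r<\infty\}$ is open and closed in the connected set $U\setminus\Delta$. Suppose it is nonempty. Then $r$ is finite and lower semicontinuous, and it satisfies the local super-mean-value inequality. So $r$ is positive and superharmonic. Purity at $z_1$ and (V2) force $r(z)\to0$ as $z\to z_1$, contradicting (MP).

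For $V'\subset V$, run the same argument in the abelian category of homomorphisms of $k$-modules. This is possible because (1) is functorial. It gives compatible splittings of $V'$ and $V$. ∎

**Proposition 6.** The functor $\mathrm{gr}$ induces an equivalence $\mathcal V_0^L\simeq\varpi_*(\mathrm{Per}_\Lambda(k)|_L)$.

*Proof.* The functor is defined by Lemma 1. The stalk of the target at $z$ is the product of the stalks at the points of $\varpi^{-1}(z)$. Lemmas 4 and 5 give essential surjectivity on stalks.

For morphisms, $(*)$ reduces us to systems pure at $z$. If their values differ, the stalk of $\mathcal Hom^{\ge0}/\mathcal Hom^{>0}$ is zero. If their values agree, the stalk of $\mathcal Hom^{>0}$ is zero. Lemma 3 gives the result in both cases. ∎

## 5. A vanishing theorem

Let $K$ be an object of $\mathcal V^D_e$, where $D$ is any spectral cover and $e>0$. For continuous functions $\psi\le\psi'\le\psi+e$, put
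$$K[\psi,\psi']=K^{>\psi}/K^{>\psi'}.$$
Morphisms with $\nu>e$ act as zero on this quotient. It is therefore a globally defined sheaf, even though the local pieces of $K$ glue only approximately. It is supported in $\operatorname{supp}(\psi'-\psi)$.

We abbreviate plurisubharmonic to *psh*.

**Proposition 7.** Let $O\subset\mathbb C^c$ be open, $D$ a spectral cover of $O$, and $K\in\mathcal V^D_e(O)$. Let $\psi\le\psi'\le\psi+e$ be continuous psh functions that agree outside a compact set. Then
$$H^i(O,K[\psi,\psi'])=0\qquad\text{for } i<c.$$

*Proof.* Put $\theta=\psi'-\psi$ and $\psi_u=\psi+u\theta$. Replace $O$ by a relatively compact neighbourhood of $\operatorname{supp}\theta$. By subdividing $[0,1]$ and using long exact sequences, we may assume $3\sup\theta\le\inf e$.

*Step 1: reduction to a Morse family.* Convolve both functions with a radial mollifier of radius $\delta$. Add $\delta(1+|w|^2)+\ell$ to both, where $\ell$ is a real affine function with $|\ell|\le\delta/2$ on $O$.

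Taking $\delta=4^{-m}$ for large $m$ gives smooth strictly psh functions decreasing to $\psi$ and $\psi'$. The corresponding sheaves have colimit $K[\psi,\psi']$ and are supported in a fixed compact set. Cohomology commutes with this colimit. We may thus assume that $\psi,\psi'$ are smooth and strictly psh, and we may add a generic small affine function to both.

Call $(q,u)\in D\times[0,1]$ *critical* if, at $w=\varpi(q)$,
$$\psi_u(w)=\operatorname{Re}t(q),\qquad d\psi_u(w)=\operatorname{Re}\eta(q).$$
For each $(q,u)$, there is exactly one affine function whose addition makes it critical. This defines a map from $D\times[0,1]$ to a vector space of dimension $2c+1$.

The part of the source over $\Delta$ has dimension at most $2c-1$. The parts with $u=0$ or $u=1$ have dimension at most $2c$. By Sard's theorem, we may assume that these parts contain no critical pair, and that $0$ is a regular value on the rest.

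At a critical pair on a branch $h$, regularity means that $\theta(w)>0$ and that the Hessian of $\operatorname{Re}h-\psi_u$ is nondegenerate. The critical pairs form a closed discrete set over $\operatorname{supp}\theta$, so there are finitely many.

*Step 2: Morse theory.* Let $I=(-1,2)$. Define a sheaf $Q$ on $O\times I$ by
$$Q_{(w,u)}=K_w^{>\psi_u(w)}/K_w^{>\psi_2(w)}.$$
It is globally defined because $3\theta\le e$, and its support is proper over $I$. Locally it is the quotient of $m^{-1}F_K$, where $m(w,u)=(w,\psi_u(w))$, by a sheaf pulled back from $O$.

The covector $\iota(q)$ pulls back under $m$ to $(d\psi_u-\operatorname{Re}\eta)+\theta\,du$. This is never zero. If it were, then $\theta=0$, hence $d\theta=0$, and $(q,0)$ would be critical. So $m$ is noncharacteristic, by Lemma 1. For $u\in[0,1]$, a nonzero multiple of $du$ can lie in $SS(Q)$ only at a critical pair, and only a positive multiple can.

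Let $G$ be the derived direct image of $Q$ on $I$. Near $[0,1]$, it is locally constant outside the critical values, and its microsupport contains no negative multiple of $du$. Since the stalks of $Q$ decrease with $u$, integration along $[u,u']$ gives
$$R\Gamma(O,K[\psi_u,\psi_{u'}])\simeq\operatorname{Cone}\big(R\Gamma([u,u'],G)\to G_u\big).$$
For $[u,u']\subset[0,1]$, this is zero if the interval contains no critical value. If it contains just one, $u_0$, in its interior, then it equals
$$(R\Gamma_{\{u\ge u_0\}}G)_{u_0}[1]\simeq\bigoplus_w(R\Gamma_{\{u\ge u_0\}}Q)_{(w,u_0)}[1].\tag{2}$$
The sum runs over the base points of the critical pairs at level $u_0$.

*Step 3: the index.* The sheaf pulled back from $O$ contributes nothing to (2). Near a critical pair, (V3) gives
$$m^{-1}F_K=\bigoplus_i(E_i)_{\{u<g_i\}},\qquad g_i=(\operatorname{Re}h_i-\psi)/\theta.$$
A summand contributes only if $g_i(w)=u_0$ and $dg_i(w)=0$. By the Morse lemma, it then contributes $E_i[-\lambda]$, where $\lambda$ is the index of $g_i$ at $w$.

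The Hessian of $g_i$ at $w$ is a positive multiple of that of $\operatorname{Re}h_i-\psi_{u_0}$. It therefore has negative trace on every complex line. Every real subspace of $\mathbb C^c$ of dimension greater than $c$ contains a complex line. So the positive index is at most $c$, and $\lambda\ge c$.

Thus $R\Gamma(O,K[\psi,\psi'])$ is a finite iterated extension of complexes in degrees at least $c$. ∎

## 6. A sequence of weights

Return to §4.1, with $p\in Y$. The set $Z=\varpi(Y\cap L)$ is analytic of codimension at least $c$ in $N$. Shrink $N$ so that $Z=\{g_1=\dots=g_l=0\}$ for holomorphic functions $g_i$. Enlarge $\Delta$ to contain $Z$.

A generic $c$-plane through $z_0$ has $z_0$ as an isolated point of intersection with $Z$, and is not contained in $\Delta$. We can therefore choose affine coordinates centred at $z_0$ and balls $B\subset\mathbb C^c$, $P\subset\mathbb C^{n-c}$ such that:

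- $\bar B\times\bar P\subset N$;
- $Z$ misses $\partial B\times\bar P$;
- no slice $B\times\{y\}$ is contained in $\Delta$.

Put $M=(B\times P)\setminus Z$.

**Lemma 8.** Let $a>0$ be continuous on $N\setminus Z$. There are continuous psh functions $0<\varphi_0\le\varphi_1\le\cdots$ on $M$ such that:

1. $\varphi_0\le a$ and $\varphi_{j+1}\le2\varphi_j$;
2. $\operatorname{supp}(\varphi_{j+1}-\varphi_j)$ is proper over $P$;
3. the sequence is locally eventually constant, and its limit $\varphi_\infty$ is bounded below by a constant $b>0$.

*Proof.* The function $\tau=\log\sum|g_i|^2$ is psh. Rescale the $g_i$ so that $\tau>0$ on $\partial B\times\bar P$, and let $T$ be its maximum on $\bar B\times\bar P$. Let $a_j$ be the minimum of $a$ on the compact set $\{\tau\ge-j\}\cap(\bar B\times\bar P)$. Put
$$\chi(x)=\sum_{j\ge1}2^{-j}a_j\frac{\max(x+j,0)}{T+j}.$$
This function is positive, convex and nondecreasing, and $\chi\circ\tau\le a$ on $M$.

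Set $b=\chi(0)/(1+e^T)$. Let $\ell_j(x)=b+be^{-j}(x+j+1)$, the tangent line to $b(1+e^x)$ at $-j$. Define
$$\varphi_0=\chi\circ\tau,\qquad \varphi_j=\max(\chi,\ell_1,\dots,\ell_j)\circ\tau.$$
These functions are psh.

We have $\ell_j\le\chi$ on $[0,T]$, and $\ell_j<0$ near $-\infty$. Hence $\varphi_{j+1}-\varphi_j$ is supported in a set $\{-R_j\le\tau\le0\}$, which is proper over $P$.

On $[-j,\infty)$ we have $\ell_i\le\ell_j$ for $i\ge j$, and $\ell_j>b$. This proves (3).

Finally, on the support of $\varphi_{j+1}-\varphi_j$, that difference is bounded and $\varphi_j\ge\chi(-R_j)>0$. Inserting finitely many convex combinations between consecutive terms gives $\varphi_{j+1}\le2\varphi_j$. ∎

Let $D=(L\times_NL)_{\rm red}$. For every $K\in\mathcal V^D_{\varphi_j}(M)$,
$$H^i(M,K[\varphi_j,\varphi_{j+1}])=0\qquad(i<c).\tag{3}$$
To see this, restrict to a slice $M\cap(B\times\{y\})$. The set $\Delta$ is nowhere dense in it, so $D$ restricts to a spectral cover and (V1)–(V3) persist. Proposition 7 and proper base change show that the direct images on $P$ vanish in degrees below $c$. The Leray spectral sequence gives (3).

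Since $\varpi^{-1}(z_0)=\{p\}$, there is a ball $U\subset B\times P$ about $z_0$ over which any two values of $t$ differ by less than $b$. By (V1), for all systems $V,W$ of type $L$,
$$\mathcal Hom(V,W)^{>\varphi_\infty}=0\quad\text{on }U\setminus Z.\tag{4}$$

## 7. Proof of the theorem

The statements are local near a point $p\in Y$. For existence, this is because the uniqueness statements already proved at each stage let local extensions glue. We use Proposition 6 and the notation of §6, shrinking $N$ when needed.

### Part (1): faithfulness

Represent a morphism by a nonzero $f\in\mathcal Hom(V,W)^{\ge0}(N)$. If the morphism vanishes outside $Y$, then $\nu(f)>0$ on $N\setminus\Delta$.

On that set, $\nu(f)$ is locally a minimum of finitely many harmonic functions, so it is superharmonic. By (MP) and continuity, $\nu(f)>0$ on $N$. Hence $\mathrm{gr}f=0$.

### Part (2): extension of morphisms

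Let $V,W$ be of type $L$ on $N$. A morphism $\mathrm{gr}\,V\to\mathrm{gr}\,W$ outside $Y$ gives a section of $\mathcal Hom^{\ge0}/\mathcal Hom^{>0}$ on $N\setminus Z$.

Choose lifts near the members of a locally finite family of compact sets whose interiors cover $N\setminus Z$. Their differences have continuous positive valuations. So the section lifts modulo $\mathcal Hom^{>a}$ for some continuous $a>0$.

Apply Lemma 8 with $c=2$. The obstruction to passing from $\varphi_j$ to $\varphi_{j+1}$ lies in
$$H^1(M,\mathcal Hom(V,W)[\varphi_j,\varphi_{j+1}]),$$
which vanishes by (3). The successive lifts stabilize locally. By (4), they give a section $f$ of $\mathcal Hom(V,W)^{\geq 0}$ on $U\setminus Z$.

This set is connected, and $V,W$ are constant on $U$. Thus $f$ extends to $U$, and $\nu(f)\ge0$ by continuity. Part (1), applied to $\varpi^{-1}(Z)$, shows that $\mathrm{gr}f$ agrees with the given morphism on $\varpi^{-1}(U)\setminus Y$.

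### Part (3): extension of objects

An object outside $Y$ gives $\xi\in\mathcal V^L_0(N\setminus Z)$.

*Approximate gluing.* By paracompactness, after refining a cover, we can represent $\xi$ by systems $V_\alpha$ of type $L$ and transition maps $f_{\alpha\beta}$ satisfying
$$\nu(f_{\alpha\beta})\ge0,\qquad f_{\alpha\alpha}=1,\qquad\nu(f_{\alpha\beta}f_{\beta\gamma}-f_{\alpha\gamma})>0.$$
We may take the cover to be locally finite, with these data defined near the compact closures of its members and their intersections. The last valuations then exceed a single continuous function $a>0$. So $\xi$ lifts to $\mathcal V_a^L(N\setminus Z)$.

Apply Lemma 8 with $c=3$. We obtain a lift $\xi_0\in\mathcal V^L_{\varphi_0}(M)$.

*Improving the gluing.* Given $\xi_j\in\mathcal V^L_{\varphi_j}(M)$, consider the stack of its lifts to $\mathcal V^L_{\varphi_{j+1}}$. Lifts exist locally. Any two are locally isomorphic, because morphisms lift locally and $1+f$ is invertible when $\nu(f)>0$. So this stack is a gerbe.

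Since $\varphi_{j+1}\le2\varphi_j$, the ideal $\mathcal Hom^{>\varphi_j}/\mathcal Hom^{>\varphi_{j+1}}$ has square zero. The map $f\mapsto1+f$ therefore identifies the band of the gerbe with the abelian sheaf
$$\mathcal End(\xi_j)[\varphi_j,\varphi_{j+1}].$$
Here $\mathcal End(\xi_j)\in\mathcal V^D_{\varphi_j}(M)$ is glued from the local endomorphism systems by conjugation.

By (3), this sheaf has vanishing $H^2$. The gerbe therefore has a global object $\xi_{j+1}$ [Gi, IV.3.4].

The weights stabilize locally, so the $\xi_j$ define an object of $\mathcal V^L_{\varphi_\infty}(M)$. By (4), its gluing is exact on $U\setminus Z$. We obtain a system $V$ of type $L$ on $U\setminus Z$ with $\mathrm{gr}\,V\simeq\xi$.

*Extending $V$.* The set $U\setminus Z$ is simply connected, so $V$ is constant as a local system. Let $C$ bound $|\eta|$ over $U$. By (V3), for $v\ne0$ the function $z\mapsto\nu_z(v)$ is locally $C$-Lipschitz on $U\setminus\Delta$.

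Any two points of $U\setminus\Delta$ are joined in that set by paths of length arbitrarily close to their distance. Indeed, the complex line through them meets $\Delta$ in a discrete set. So the functions $\nu(v)$ are $C$-Lipschitz on $U\setminus\Delta$, and they extend uniquely to $C$-Lipschitz functions on $U$.

By continuity, the extensions are valuations, and they agree with the given ones on $U\setminus Z$. Condition (V1) holds because $\Gamma$ is closed. Condition (V2) follows from the uniform Lipschitz bound. Condition (V3) holds because $Z\subset\Delta$.

Thus $V$ extends to a system of type $L$ on $U$. By Part (2), the isomorphism between $\mathrm{gr}\,V$ and the given object extends from $\varpi^{-1}(U\setminus Z)$ to $\varpi^{-1}(U)\setminus Y$. This proves (3).

### Part (4): extension of subobjects

Write $\mathcal F=\mathrm{gr}\,V$ on $L$. Let $\mathcal S$ be the sheaf of diagonal subsystems of $V$. Put
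$$\mathcal G_e=1+\mathcal End(V)^{>e},\qquad\mathcal S_e=\mathcal S/\mathcal G_e.$$
We first show that $\mathrm{gr}$ identifies $\mathcal S_0$ with the sheaf of subobjects of $\varpi_*\mathcal F$. Subobjects form a sheaf because, by Part (1), they have no nontrivial automorphisms over $\mathcal F$.

*Surjectivity at $z$.* Decompose $V$, and a model of the subobject, into summands pure at $z$. By Lemma 3, the inclusion is represented by maps $f_s:V'_s\to V_s$ with $\nu(f_s)\ge0$. Injectivity on microstalks says that $f_s$ preserves valuations at generic points. By continuity it does so everywhere. Its image is diagonal by Lemma 5.

*Injectivity at $z$.* As in $(*)$, a diagonal pair $V'\subset V$ has compatible splittings at $z$. Suppose two diagonal subsystems give the same subobject. By Lemma 3, they have the same image in each $\mathrm{gr}_z^sV$. The automorphism comparing the two splittings of $V$ lies in $\mathcal G_0$ near $z$, and it carries one subsystem to the other.

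A subobject outside $Y$ is therefore a section of $\mathcal S_0$ on $N\setminus Z$. As in Part (3), it lifts to $\mathcal S_a$ for some continuous $a>0$. Apply Lemma 8 with $c=2$.

Suppose a section of $\mathcal S_{\varphi_j}$ is given, and let $V'$ be a local representative. Put
$$\mathcal P=\{f\in\mathcal End(V):fV'\subset V'\},\qquad K=\mathcal End(V)/\mathcal P.$$
Give $K$ the quotient valuation, namely the maximum over lifts. It satisfies (V1) and (V2). It satisfies (V3) because, $V'$ being diagonal, $\mathcal P$ is the sum of its matrix blocks.

Two choices of $V'$ differ locally by some $g\in\mathcal G_{\varphi_j}$, and conjugation by $g$ identifies the corresponding systems $K$. Changing $g$ alters this identification by a map with $\nu>\varphi_j$. So these systems define an object $K\in\mathcal V^D_{\varphi_j}(M)$.

The abelian sheaf $\mathcal G_{\varphi_j}/\mathcal G_{\varphi_{j+1}}=\mathcal End(V)[\varphi_j,\varphi_{j+1}]$ acts locally transitively on the lifts of our section to $\mathcal S_{\varphi_{j+1}}$. The stabilizer is $\mathcal P[\varphi_j,\varphi_{j+1}]$. The lifts therefore form a torsor under $K[\varphi_j,\varphi_{j+1}]$, and this torsor is trivial by (3).

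Passing to the limit and using (4), we obtain a diagonal subsystem $V'\subset V$ on $U\setminus Z$. It is a constant submodule, so it extends to $U$. The extension is diagonal because $Z\subset\Delta$. By Part (2), $\mathrm{gr}\,V'\to\mathcal F$ extends the given subobject and is the unique such extension. ∎
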